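\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{rem}{Remark}
\newtheorem*{assumptions}{Assumptions}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\Bb}{\mathcal B}\newcommand{\Cc}{\mathcal C}
\newcommand{\Ee}{\mathcal E}\newcommand{\Jj}{\mathcal J}
\newcommand{\Mm}{\mathcal M}\newcommand{\Ss}{\mathcal S}
\newcommand{\Tt}{\mathcal T}\newcommand{\Xx}{\mathcal X}
\newcommand{\Yy}{\mathcal Y}\newcommand{\Zz}{\mathcal Z}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\H}{}\let\H\relax
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
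\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\diag}{diag}

\title{The crossover from GOE to Poisson statistics\\ for the Anderson model on long boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the local eigenvalue statistics of the Anderson model on an $n\times d$ box whose length is comparable to the localization length $\ell\asymp d/\lambda^2$. The disorder strength $\lambda$ is at most a fixed negative power of $d$, and the single-site law needs only three moments. For energies outside a small set, the rescaled eigenvalues converge to a point process $\Xi_s$ that depends only on $s=\lim n/\ell$ and is described by an explicit matrix SDE. The laws $\Xi_s$ are all different, $\Xi_0$ is the ${\rm Sine}_1$ process, and $\Xi_s$ tends to a Poisson process as $s\to\infty$. The proof rests on a central limit theorem for products of random symplectic matrices of growing size.
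\end{abstract}

\tableofcontents

\section{Introduction and results}

This paper concerns the eigenvalues, near a given energy, of the Anderson model on an $n\times d$ box,
\begin{equation}\label{eq-H}
(H\psi)_k=\psi_{k+1}+\psi_{k-1}+(\mathbb Z_d+\lambda V_k)\psi_k,\qquad \psi_k\in\RR^d,\quad\psi_0=\psi_{n+1}=0 .
\end{equation}
Here $\mathbb Z_d$ is the adjacency matrix of a path with $d$ vertices. The $V_k$ are diagonal, with i.i.d.\ entries of mean zero and variance one. For $d=1$ and small $\lambda$ there is one critical length, $n\asymp\lambda^{-2}$, at which the eigenvalue process has a limit given by a stochastic differential equation (SDE) \cite{KVV}. For large $d$ this length splits into two.
\begin{itemize}
\item The mean free path is of order $\lambda^{-2}$. A wave crosses a shorter box almost without scattering.
\item The localization length was predicted by Thouless \cite{Th} to be of order $d\lambda^{-2}$. Between the two lengths transport should be diffusive.
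\end{itemize}
Valk\'o and Vir\'ag \cite{VV} and Sadel and Vir\'ag \cite{SV} proved that GOE statistics occur along certain sequences of boxes. These sequences come from a diagonal argument and satisfy $\lambda^2n\to0$, so the boxes are shorter than the first length.

\begin{question}
How long can the box be before GOE statistics break down, and what replaces them?
\end{question}

We answer this for all $\lambda\le d^{-C}$ (Theorems \ref{theo-A} and \ref{theo-Xi}). GOE statistics persist up to an explicit length $\ell\asymp d\lambda^{-2}$, and fail at every positive multiple of $\ell$. On that scale one sees a one-parameter family of point processes that connects ${\rm Sine}_1$ to Poisson.

Such a crossover was predicted by supersymmetric methods, see for instance \cite{AF}. Rigorous results have concerned random band matrices, where the two sides of the transition were settled in \cite{YY,ER} and \cite{Dro,FZ}. At the threshold, T.~Shcherbina \cite{Sh} treated characteristic polynomials. The closest earlier result is that of Ghosal and Remy \cite{GR}, who obtained a critical family of point processes between sine and Poisson for Gaussian band matrices in the unitary class. In band matrices all entries within the band are random. In \eqref{eq-H} there is one random variable per site, the symmetry is orthogonal, and waves travel in channels with different velocities, some of them very small. For this model, diffusion is known somewhat beyond the kinetic time \cite{BDH}, and transfer matrix SDEs were derived at fixed width in \cite{BR,VV,SV}. To our knowledge the critical eigenvalue statistics had not been determined.

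The difficulty is that the SDE of \cite{VV,SV} has size of order $d$ and must be followed for a time of order $d$. Its solution is then exponentially large, and its noise is not isotropic. We proceed in three steps.

First, we look only at the $p\times p$ matrix $g^\top(H-E)^{-1}g$, where $g$ consists of $p$ Gaussian test vectors. For large $p$ this matrix determines the eigenvalues near $E$.

Second, we build the box slice by slice, with a clean lead attached at its right end. Up to a drift, the $p\times p$ matrix then evolves as a martingale. Its quadratic variation is governed by the Milne problem of radiative transfer, and converges to a function of the matrix itself.

Third, we replace the lead by the Dirichlet condition. This changes the matrix by order one. We identify the change by proving that it has an approximate ${\rm U}(p)$ symmetry. No universality theorem for random matrices is used.

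\subsection{General SDE limits}

Let $\Bb,\Bb'$ be independent real symmetric $p\times p$ Brownian motions with $\EE\,\Bb_{ab}\Bb_{cd}=t(\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc})$. For $s\ge0$ let
\begin{equation}\label{eq-lim}
d\Zz=\sqrt s\;\Yy^{1/2}(d\Bb+i\,d\Bb')\,\Yy^{1/2}+i\,dt,\qquad \Yy=\im\Zz,\qquad\Zz_0=0 .
\end{equation}
Scalars stand for multiples of the identity. Let $\Cc$ be an independent \emph{Cauchy matrix}, that is, a real symmetric $p\times p$ matrix with density proportional to $\det(1+\Cc^2)^{-(p+1)/2}$. Equivalently, its Cayley transform belongs to the circular orthogonal ensemble (COE). Put
\begin{equation}\label{eq-Xs}
\Xx^{(p)}_s=\re\Zz_1+\Yy_1^{1/2}\,\Cc\,\Yy_1^{1/2}.
\end{equation}
Cauchy matrices are the real analogue of the Hua--Pickrell ensembles of \cite{BO}. Related matrix diffusions appear in the Dufresne and Bougerol identities of \cite{RV,As}.

We obtain \eqref{eq-Xs} as the limit of a diffusion with $N$ channels. Its state is a triple $(r,u,Z)$. Here $r$ is a symmetric unitary $N\times N$ matrix, $u\in\CC^{N\times p}$ satisfies $u=-r\bar u$, and $Z$ is a complex symmetric $p\times p$ matrix with $\im Z=u^*u$. For Hermitian $A$, complex symmetric $B$ and $\eta\in\CC^{N\times p}$, let $D_{A,B,\eta}$ be the vector field
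\begin{equation}\label{eq-field}
\begin{gathered}
\delta r=i(Ar+rA^\top+B+r\bar Br),\qquad \delta u=i(A+r\bar B)u+i(\eta+r\bar\eta),\\
\delta Z=2u^\top\bar Bu+2(\bar\eta^\top u+u^\top\bar\eta).
\end{gathered}
\end{equation}
We write $\av x=N^{-1}\sum_ix_i$ for $x\in\RR^N$, and fix a small absolute constant $\eps>0$.

\begin{assumptions}
The numbers $a_1,\dots,a_N\ge\frac12$ satisfy $\av a\le C$ and $\av{a^2}\le CN^\eps$. The matrix $\omega$ is positive semidefinite, with nonnegative entries and row sums at most $C$. We put $\sigma_{ij}=a_ia_j(1+\omega_{ij})/N$.
\end{assumptions}

Let $A_{ij}$ $(i<j)$, $B_{ij}$ $(i\le j)$ and $\eta_{jb}$ be independent circular complex Brownian motions, with variances $\sigma_{ij}$, $\sigma_{ij}$ and $a_j/(2TN\av a)$ per unit time. Let $(A_{ii})_i$ be an independent real Brownian vector with covariance $\sigma$. The diffusion is the Stratonovich flow of \eqref{eq-field} driven by $(A,B,\eta)$ on $[0,T]$, started at $(r_0,0,0)$.

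\begin{theo}\label{theo-SDE}
Let $N\to\infty$ with $T\ge N^{1/3}$ and
\[
\frac{2\av a}{\av{a^{-1}}}\,\frac TN\longrightarrow s\in[0,\infty).
\]
For arbitrary symmetric unitary $r_0$ and $\zeta$, we have $(Z_{tT})_{t\le1}\Rightarrow(\Zz_t)_{t\le1}$ and
\begin{equation}\label{eq-closed}
X:=Z_T+2i\,u_T^\top(r_T+\zeta)^{-1}u_T\;\Longrightarrow\;\Xx_s^{(p)} .
\end{equation}
\end{theo}

The matrix $X$ is real. We call it the \emph{closed matrix}.

\subsection{The crossover for random Schr\"odinger operators}

The eigenvalues of $\mathbb Z_d$ are $e_j=2\cos(\pi j/(d+1))$. Channel $j$ is \emph{elliptic} if $|E-e_j|<2$, and \emph{hyperbolic} if $|E-e_j|>2$. For an elliptic channel write $E-e_j=2\cos k_j$ with $k_j\in(0,\pi)$, and let $v_j=2\sin k_j$ be its velocity. With sums over elliptic channels, put
\begin{equation}\label{eq-ell}
\nu=n\sum_jv_j^{-1},\qquad \ell=\frac{d+1}{2\lambda^2}\;\frac{\sum_jv_j}{\sum_jv_j^{-1}} .
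\end{equation}

\begin{theo}\label{theo-A}
There is a constant $C$ with the following property. For every compact $I\subset(-4,4)\setminus\{0\}$ there are sets $\Ee_d\subset I$ with $|I\setminus\Ee_d|=O(d^{-\eps})$ such that the following holds. Suppose the single-site law has a finite third moment. Let $d\to\infty$, and let $E\in\Ee_d$, $\lambda$ and $n$ depend on $d$, with
\[
\lambda\le d^{-C},\qquad\lambda^2n\ge\sqrt d,\qquad n/\ell\to s\in[0,\infty).
\]
Then the eigenvalue process of $\nu(H-E)$ converges in law, in the vague topology, to
\[
\Xi_s:=\lim_{p\to\infty}\big\{p/x:\ x\in\operatorname{spec}\Xx_s^{(p)}\big\},
\]
where the limit defining $\Xi_s$ also exists in law.
\end{theo}

\begin{theo}\label{theo-Xi}
\begin{enumerate}
\item[\rm(i)] $\Xi_0$ is the ${\rm Sine}_1$ process of intensity $1/\pi$.
\item[\rm(ii)] The law of $\Xi_s$ is continuous in $s$. As $s\to\infty$ it converges to the Poisson process of intensity $1/\pi$.
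\item[\rm(iii)] The laws of the $\Xi_s$, $0\le s<\infty$, are pairwise distinct. The probability that $\Xi_s$ has two points in $[-\delta,\delta]$ is $O_s(\delta^3)$, so none of them is Poisson.
\end{enumerate}
\end{theo}

\begin{rem}
\begin{enumerate}
\item[\rm(i)] The sets $\Ee_d$ are specified in Section \ref{sec-RSO}. By the Borel--Cantelli lemma on dyadic blocks, almost every $E\in I$ lies in $\Ee_d$ for a set of $d$ of density one. Bernoulli potentials are allowed.
\item[\rm(ii)] A diagonal argument gives Poisson statistics for \eqref{eq-H} when $n/\ell\to\infty$ slowly enough. We do not treat arbitrary rates.
\item[\rm(iii)] The constant $C$ is large, so the width is much smaller than the mean free path. Fixed $\lambda$ is beyond this paper.
\end{enumerate}
\end{rem}

Section \ref{sec-pp} reduces eigenvalues to $p\times p$ matrices. Section \ref{sec-evol} contains the estimates for the diffusion, and Section \ref{sec-proof} the proof of Theorem \ref{theo-SDE}. Theorem \ref{theo-A} is proved in Section \ref{sec-RSO} and Theorem \ref{theo-Xi} in the appendix.

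\section{A limit theorem for point processes}\label{sec-pp}

The following is a version of the ergodic method of Olshanski and Vershik \cite{OV}. For $\varpi=(\alpha,\beta,\gamma)\in\ell^2\times\RR\times[0,\infty)$ let
\begin{equation}\label{eq-OV}
X^{(p)}_\varpi=\sum_j\alpha_j(g_jg_j^\top-1)+\beta+\sqrt\gamma\,\Bb_1,
\end{equation}
where the $g_j\in\RR^p$ are independent standard Gaussian vectors. A random $\varpi$ is always independent of the $g_j$ and of $\Bb_1$. Let $\Xi(\varpi)=\{1/\alpha_j:\alpha_j\ne0\}$.

\begin{prop}\label{prop-pp}
Let $\varpi_m$ be random, and suppose $X^{(p)}_{\varpi_m}\Rightarrow X^{(p)}$ for every $p$. Then there is a random $\varpi$ such that $X^{(p)}$ has the law of $X^{(p)}_\varpi$ for every $p$. Moreover $\Xi(\varpi_m)\Rightarrow\Xi(\varpi)$, and $\{p/x:x\in\operatorname{spec}X^{(p)}\}\Rightarrow\Xi(\varpi)$ as $p\to\infty$.
\end{prop}

\begin{proof}
Put $M^2=\sum\alpha_j^2+\gamma$. Given $\varpi$, the $(1,2)$ entry of \eqref{eq-OV} has variance $M^2$ and fourth moment $O(M^4)$. It thus exceeds $cM$ in modulus with probability at least $c$, so $M(\varpi_m)$ is tight. The $(1,1)$ entry has mean $\beta$ and variance $2M^2$, so $\beta(\varpi_m)$ is tight too.

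Along a subsequence, $M$, $\beta$ and the ordered positive and negative $\alpha_j$ converge jointly in law. Define $\varpi$ by these limits, with $\gamma=M^2-\sum\alpha_j^2$. The central limit theorem for the small terms in \eqref{eq-OV} identifies $X^{(p)}$ with $X_\varpi^{(p)}$. Also $\Xi(\varpi_m)\Rightarrow\Xi(\varpi)$ along the subsequence.

Now fix $\varpi$ and $\delta>0$. At most $M^2/\delta^2$ indices have $|\alpha_j|>\delta$, and their vectors $g_j/\sqrt p$ become orthonormal as $p\to\infty$. By Bernstein's inequality and a net argument, $X_\varpi^{(p)}-\sum_{|\alpha_j|>\delta}\alpha_jg_jg_j^\top$ has norm at most $C\delta p+o(p)$ with probability tending to one. By Weyl's inequality the ordered eigenvalues of $X_\varpi^{(p)}/p$ converge to the ordered $\alpha_j$. This proves the last claim, and shows that the law of $\Xi(\varpi)$ does not depend on the subsequence.
\end{proof}

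\section{Evolution equation and estimates}\label{sec-evol}

Put $\kappa=\av a$ and $a_*=\max a_i\le CN^{(1+\eps)/2}$, and write $a$ also for $\diag(a_i)$. We write $x\preceq y$ if $x\le C'N^{C\eps}y$ with an absolute constant $C$. ``Polynomial'' means at most a fixed power of $N$. For a vector or an $N\times p$ matrix $x$, let $\rho(x)=\Tr x^*ax$.

Let $\Lambda=\diag(\sum_j\sigma_{ij})$ and $d\Jj=i(dA+r\,d\bar B)$, so that $\EE\,d\Jj^*d\Jj=2\Lambda\,dt$. In It\^o form the diffusion reads
\begin{equation}\label{eq-Ito}
\begin{aligned}
dr&=i(dA\,r+r\,dA^\top+dB+r\,d\bar B\,r)-(\Lambda r+r\Lambda)\,dt-\big((2-\delta_{ij})\sigma_{ij}r_{ij}\big)_{ij}\,dt,\\
du&=d\Jj\,u-\Lambda u\,dt+i(d\eta+r\,d\bar\eta),\\
dZ&=2u^\top d\bar B\,u+2(d\bar\eta^\top u+u^\top d\bar\eta)+(i/T)\,dt .
\end{aligned}
\end{equation}
All our martingale estimates follow from
\begin{equation}\label{eq-star}
\EE|x^\top dA\,y|^2+\EE|x^\top dB\,y|^2\le\frac CN\,\rho(x)\rho(y)\,dt,\qquad \EE|x^\top d\eta|^2\le\frac C{NT}\,\rho(x)\,dt .
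\end{equation}
Only $d\bar B$ and $d\bar\eta$ drive $Z$. Hence bounded holomorphic functions of $Z_t+i(1-t/T)$ are martingales.

\subsection{Symmetries and two crude bounds}

The state is encoded by the symmetric unitary matrix of size $N+p$
\[
S=\begin{pmatrix}r+2i\,uRu^\top&-2i\,uR\\-2i\,Ru^\top&2iR-1\end{pmatrix},\qquad R=(Z+i)^{-1}.
\]
Such matrices parametrize the Lagrangian subspaces of $\RR^{2N+2p}$. The symplectic Lie algebra acts on $S$ by the first formula in \eqref{eq-field}, with matrices $A,B$ of size $N+p$. The fields $D_{A,B,\eta}$ belong to this algebra.

The subalgebra $\mathfrak{sp}(2p,\RR)$ supported in the last $p$ coordinates gives fields that we denote by $\Tt_b$. They commute with all $D_{A,B,0}$. They include the generators of the affine maps $(r,u,Z)\mapsto(r,uc,c^\top Zc+m)$ with $c,m$ real. They also include the \emph{rotations} $S\mapsto\hat USU^{\circ}$, where $\hat U=1_N\oplus U$, $U^\circ=\hat U^\top$ and $U\in{\rm U}(p)$.

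For $\delta\ge0$ let $X^\delta$ be given by \eqref{eq-closed} with $(1+\delta)\zeta$ in place of $\zeta$. Its Cayley transform is
\[
\Ss^\delta:=2i(X^\delta+i)^{-1}-1=S_{22}-S_{21}\big(S_{11}+(1+\delta)\zeta\big)^{-1}S_{12}.
\]
This is a contraction, on which $\Tt_b$ acts by the same formula as on $S$. For $\delta=N^{-20}$ it is a smooth function of $S$ with polynomially bounded derivatives.

Write $D_\xi=D_{\xi,0,0}$ for Hermitian $\xi$. The law of the noise is invariant under diagonal unitaries. So for real diagonal $\theta$, the field $D_\theta$ commutes with the semigroup $P_t$ of the diffusion. So do the real translations of $Z$. Let $\mathfrak c$ be the span of these two kinds of fields, and let $\mathfrak h$ be the Lie algebra spanned by $\mathfrak c$ and all $D_{A,B,\eta}$.

\begin{lemma}\label{lem-reg}
If $f$ and its derivatives of order at most $k$ along $\mathfrak h$ are polynomially bounded, then the same holds for $P_tf$, uniformly in $t$. For $t\ge1$, only derivatives of $f$ along $\mathfrak c$ are needed. This remains true if $\eta$ is omitted from both the diffusion and $\mathfrak h$.
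\end{lemma}

\begin{proof}
The diffusion is $x_t=\Phi_tx_0$, where $\Phi$ is a Brownian motion in the group of $\mathfrak h$. For $t\le kh$, where $h=N^{-C}$, the matrix ${\rm Ad}\,\Phi_t$ has bounded moments and we can differentiate directly.

For $t\le h$, $D\in\mathfrak h$ and bounded $F$, we have $DP_hF(x_0)=\EE[({\rm Ad}\,\Phi_tD)P_{h-t}F(x_t)]$. Split ${\rm Ad}\,\Phi_tD=D_t'+D_t''$, where $D_t''\in\mathfrak c$ and $D'_t$ has $A$ with zero diagonal. The noise covariance is at least $N^{-C}$ on fields of the second type. Averaging over $t\in[0,h]$ gives, as in the Bismut--Elworthy--Li formula \cite{EL},
\[
DP_hF(x_0)=\EE[W\,F(x_h)]+\frac1h\int_0^h\EE\big[(D''_tF)(x_h)\big]dt .
\]
Here $W$ is a stochastic integral with polynomial moments. Neither $W$ nor $D_t''$ depends on $x_0$. Apply this formula on $k$ consecutive intervals, and commute the fields of $\mathfrak c$ through the semigroup.
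\end{proof}

\begin{lemma}\label{lem-Weg}
For $t\ge1$ and any initial state, $\PP(\|(r_t+\zeta)^{-1}\|>N^4)\le CN^{-1/2}$.
\end{lemma}

\begin{proof}
Since $\omega\ge0$, the diagonal of $A$ contains an independent Brownian motion in the direction $a$. As $D_a$ commutes with the generator, $r_t$ has the law of $e^{ixa}r'e^{ixa}$, where $x$ is independent of $r'$ and Gaussian with variance $t/N$.

The function $x\mapsto(1+\zeta^{-1}e^{ixa}r'e^{ixa})^{-1}$ is holomorphic in the upper half-plane, has positive real part, and is bounded on $\im x=1$. Apply Kolmogorov's weak type inequality to its entries, after polarization. It shows that, in any real unit interval, the norm exceeds $N^4$ on a set of measure $O(N^{-1})$. The suprema of the Gaussian density over the unit intervals add up to $O(\sqrt N)$.
\end{proof}

In particular, for $\delta=N^{-20}$ we have $X^\delta-X\to0$ in probability whenever $\|u_T\|$ is tight.

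\subsection{Intensities}

Fix $c\in\CC^p$ with $|c|\le1$, and let $w=uc$. Put
\[
J_i=|w_i|^2,\qquad F=\sum_iJ_i,\qquad\rho=\sum_ia_iJ_i,\qquad K_{ij}=|r_{ij}|^2,\qquad h=a+Ka .
\]
The matrix $K$ is doubly stochastic. Hence $\av h=2\kappa$, $\av{ah}\le2\av{a^2}$ and $h_i\le2a_*$. By \eqref{eq-Ito} and \eqref{eq-star},
\begin{equation}\label{eq-J}
dJ_i=(-2\Lambda_iJ_i+s_i)\,dt+dM_i,\qquad 0\le s_i\le\frac CNh_i(1+\rho),\qquad d[M_i]\le4J_is_i\,dt,
\end{equation}
where $M$ is a martingale. For a real vector $\chi$, the bounds \eqref{eq-star} and $\rho(x)\le a_*|x|^2$ give
\begin{equation}\label{eq-QV}
d\Big[\sum_i\chi_iM_i\Big]\le\frac{Ca_*}N(1+\rho)\sum_i\chi_i^2J_i\,dt .
\end{equation}
Let $\tau$ be a stopping time before which $F\le R$, where $R$ is fixed.

\begin{lemma}\label{lem-mom}
For every $k\ge1$ and any initial state, $\|\rho_t1_{t<\tau}\|_{L^k}\le C_{k,R}\big(N^\eps+\min(\rho_0,1/t)\big)$.
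\end{lemma}

\begin{proof}
We have $\Lambda_i\ge\kappa a_i$ and $a_*/N\to0$. By \eqref{eq-J} and \eqref{eq-QV}, the drift of $(1+\rho)^k$ is therefore at most
\[
k(1+\rho)^{k-1}\Big(-\kappa\sum_ia_i^2J_i+CN^\eps(1+\rho)\Big).
\]
Also $\sum a_i^2J_i\ge\rho^2/R$. By Jensen's inequality, $m(t)=\EE(1+\rho_t)^k1_{t<\tau}$ satisfies $m'\le-c\,m^{1+1/k}+CN^\eps m$. This implies the claim.
\end{proof}

Next we find the leading terms in the equations for $J$ and $K$. Let $|\cdot|_1$ be the sum of the moduli of all entries. It\^o's formula gives, with martingales $M$ and $M'$,
\begin{align}
dJ&=\big(-2\kappa aJ+h\rho/N+e\big)dt+dM,&|e|_1&\le C(a_*\rho/N+1/T),\label{eq-J2}\\
dK&=\big(-2\kappa(aK+Ka)+hh^\top/N+e'\big)dt+dM',&|e'|_1&\le C\av{a^2}.\label{eq-K}
\end{align}
Indeed, the main terms come from pairing each noise entry with its own conjugate, with $a_ia_j/N$ in place of $\sigma_{ij}$. The remaining terms are as follows.
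\begin{itemize}
\item In \eqref{eq-J2}, the noise $\eta$ contributes $O(1/T)$. The symmetry $B_{kl}=B_{lk}$ contributes $|(ra\bar w)_i|^2/N$. This term, the terms containing $\omega$, and the corrections for $k=l$ sum to $O(\sum a_i^2J_i/N)$.
\item In \eqref{eq-K}, the symmetry of $B$ contributes $|(rar^*)_{ij}|^2/N$. The correlation of $dA\,r$ with its transpose and the last term of $dr$ contribute $O(\sigma_{ij}K_{ij}+\delta_{ij}\sum_k\sigma_{ik}K_{ik})$. These terms, the terms containing $\omega$, and the corrections for $k=l$ sum to $O(\av{a^2})$.
\end{itemize}

Without $e'$ and $M'$, \eqref{eq-K} is Ambartsumian's equation for diffuse reflection \cite{Ch}. Let $K^0(t)$ be its solution with $K^0(0)=0$, and let $h^0=a+K^0a$. The $t$-derivative of $K^0$ solves a linear equation that preserves positivity, so $K^0$ increases. The deficiency $\Delta_i=1-\sum_jK^0_{ij}$ satisfies
\[
\Delta'=-2\kappa a\Delta+h^0\av{a\Delta},\qquad\av\Delta'=-\av{a\Delta}^2 .
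\]
Hence $\Delta\ge0$, and the decreasing function $\av{a\Delta}$ is at most $t^{-1/2}$. So $K^0$ increases to a doubly stochastic stationary solution $K^*$. With $h^*=a+K^*a$, we have $|h^*-h^0(t)|_1\le Nt^{-1/2}$.

Multiply the stationary equation by $(a_ia_j)^{-1}$ and sum over $i,j$. This gives $\av{h^*/a}^2=4\kappa\av{a^{-1}}$, that is, the Hopf--Bronstein relation
\begin{equation}\label{eq-cstar}
c_*:=\frac{\av{h^*}}{\av{h^*/a}}=\Big(\frac{\av a}{\av{a^{-1}}}\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{lem-h}
For $t\ge N^{1/10}$ we have $\EE|h_t-h^*|_1\preceq N^{19/20}$.
\end{lemma}

\begin{proof}
By the Markov property we may take $t=N^{1/10}$, with an arbitrary initial state. Let
\[
\Mm_{ij}(t)=\int_0^te^{-2\kappa(a_i+a_j)(t-t')}dM'_{ij}(t'),
\]
and let $0\le b\le a$ be a deterministic vector. Put $c_j=a_je^{-2\kappa a_j(t-t')}$. By \eqref{eq-star}, the integrand of $(\Mm b)_i$ has variance at most $Ca_*h_i(Kc^2)_i/N$ per unit time. Now $\sum_ih_i(Kc^2)_i\le2N\av{a^2}\|c\|_\infty$ and $\int\|c\|_\infty dt'\le C\log N$. Hence $\EE|\Mm b|^2\preceq a_*$, and so $\EE|\Mm b|_1\preceq N^{3/4}$.

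Let $Q=K-\Mm-K^0$ and $\bar h=(h+h^0)/2$. Then $Q(0)\ge0$ entrywise, and
\[
Q'=LQ+QL^\top+e'+\big((\Mm a)\bar h^\top+\bar h(\Mm a)^\top\big)/N,\qquad L=-2\kappa a+\bar ha^\top/N .
\]
Since $\bar h\ge0$ and $\av{\bar h}\le2\kappa$, the evolution generated by $L$ preserves positivity and contracts $|\cdot|_1$. The negative part of $Q$ therefore satisfies $\EE|Q_-|_1\preceq tN^{3/4}$.

Take $b=\min(a,N^{1/20})$. Then $Ka\ge Kb\ge K^0b-Q_-b-|\Mm b|$, and $|K^0(a-b)|_1\le\av{a^2}N^{19/20}$. Together with the bound on $h^*-h^0$, this gives $\EE|(h^*-h)_+|_1\preceq N^{19/20}$. Finally, $h$ and $h^*$ have the same sum.
\end{proof}

\begin{prop}\label{prop-Milne}
If $u_0=0$, then
\[
\EE\int_0^{T\wedge\tau}\Big(|\rho-c_*F|^2+\sum_ia_i^2J_i^2\Big)dt=o(T).
\]
\end{prop}

\begin{proof}
The matrix $L_*=-2\kappa a+h^*a^\top/N$ is the forward generator of a Markov chain. The chain leaves $i$ at rate $2\kappa a_i\ge\kappa$ and jumps to an independent state with law proportional to $h^*$. It therefore mixes at a fixed exponential rate. Its invariant law is proportional to $h^*/a$ and gives $a$ the mean $c_*$.

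For a probability vector evolving under $L_*$, the mean $m$ of $a$ satisfies $m'\le-2\kappa m^2+2\av{a^2}m$. Consequently $\chi_t=e^{tL_*^\top}(a-c_*)$ obeys
\[
\|\chi_t\|_\infty\preceq\min(a_*,1/t)\,e^{-ct},\qquad|\chi_t(i)|\preceq a_i .
\]
By \eqref{eq-J2} and Duhamel's formula,
\[
\rho_t-c_*F_t=\int_0^t\chi_{t-t'}\cdot\big((h-h^*)\rho\,dt'/N+e\,dt'+dM\big).
\]
We have $\int\|\chi_t\|_\infty dt\preceq1$ and $\sum\chi_i^2J_i\preceq\|\chi\|_\infty\rho$. By \eqref{eq-QV} and Lemma \ref{lem-mom}, the martingale term has variance $\preceq N^{-1/2}$. Lemmas \ref{lem-mom} and \ref{lem-h} and the Cauchy--Schwarz inequality bound the other two terms. We obtain
\[
\EE\int_0^{T\wedge\tau}|\rho-c_*F|\,dt\preceq TN^{-1/40}+N^{1/10}.
\]
Interpolation with the third moment in Lemma \ref{lem-mom} gives the first claim.

By \eqref{eq-J}, the drift of $\sum a_iJ_i^2$ is at most $-4\kappa\sum a_i^2J_i^2+Ca_*\rho(1+\rho)/N$. Integrating gives the second claim.
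\end{proof}

\section{Proof of Theorem \ref{theo-SDE}}\label{sec-proof}

\subsection{The limit of $Z$}

Equation \eqref{eq-lim} has a unique solution. Its coefficients are smooth on the cone $\Yy>0$. A solution does not leave this cone, because $\log\det\Yy$ has bounded diffusion coefficient and drift bounded below. Near $t=0$ we have $\EE\|\Yy_t-t\|^2=O(t^3)$, so $\Yy_t/t\to1$ almost surely by Doob's inequality. The coefficients are homogeneous of degree one, hence Lipschitz near the ray of scalar matrices. This gives pathwise uniqueness from $0$. Existence follows from the convergence below.

Stop the diffusion when $\|Z\|\ge R$. Let $Y=\im Z$ and $\hat\rho=u^*au$. By \eqref{eq-Ito}, $Z_t-it/T$ is a martingale with $d[Z_{ab},Z_{cd}]=0$ and
\[
\frac{d[Z_{ab},\bar Z_{cd}]}{dt}=\frac4N(\hat\rho_{ca}\hat\rho_{db}+\hat\rho_{da}\hat\rho_{cb})+O\Big(\frac1N\sum_{i,b'}a_i^2|u_{ib'}|^4+\frac{\rho(u)}{NT}\Big).
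\]
By Proposition \ref{prop-Milne} and polarization, we may replace $\hat\rho$ by $c_*Y$ and drop the error, at a total cost $o(1)$ in $L^1$. Also $4c_*^2T/N\to2s$ by \eqref{eq-cstar}. So the stopped processes $Z_{tT}$ are tight, and every limit solves \eqref{eq-lim} up to the stopping time. Letting $R\to\infty$ proves the first statement of the theorem.

\subsection{An approximate symmetry}

In this subsection $\eta=0$, and $t_N=N^{1/4}$. We show that a stretch of length $3t_N$ makes the state forget a rotation of the last $p$ coordinates. We transport the corresponding tangent vector along the flow, and use the symmetry of part of the noise to damp it. Rotating the noise in this way is familiar from integration by parts on path space \cite{Dr}.

\begin{prop}\label{prop-sym}
Let $f$ be a smooth function of $S$ with $|f|\le1$ and $|\Tt_bf|\le|b|$, whose first derivatives along $\mathfrak c$ are polynomially bounded. Let $x_0$ be a state with $Z=i$ and $\rho(u)\le N^{2\eps}$. If $\Tt_b$ generates a rotation and $|b|\le1$, then
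\[
|(P_{3t_N}\Tt_bf)(x_0)|\preceq N^{-1/8}.
\]
\end{prop}

\begin{proof}
Put $f_t=P_{3t_N-t}f$. We have $\Tt_bf_t=P_{3t_N-t}\Tt_bf$ for every $b$. A rotation is generated by a Hermitian $p\times p$ matrix $b$, and by linearity we may assume $b\ge0$.

At $x_0$ we have $S_{12}=-u$, $S_{22}=0$ and $u^*S_{11}=0$. Hence $\Tt_b=D_{\xi_0}$ at $x_0$, with $\xi_0=ub^\top u^*\ge0$. We must bound $D_{\xi_0}f_0(x_0)$.

\medskip\noindent\emph{Step 1: transport.}
Write a tangent vector as $\mathsf v=D_\xi+(0,y,m)$, where $y$ and $m$ are additional variations of $u$ and $Z$. Linearizing \eqref{eq-Ito} and using $\bar ru=-\bar u$ shows that the flow transports $\mathsf v$ by
\begin{equation}\label{eq-lift}
\begin{aligned}
d\xi&=d\Jj\,\xi+\xi\,d\Jj^*-(\Lambda\xi+\xi\Lambda)\,dt+\EE[d\Jj\,\xi\,d\Jj^*],\\
dy&=d\Jj\,y-\Lambda y\,dt+\xi\,dB\,\bar u-r\bar\xi\,d\bar B\,u+i\,r\,\EE[d\bar B\,\xi\,dB]\,\bar u,\\
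dm&=2(y+i\xi u)^\top d\bar B\,u+\text{transpose}.
\end{aligned}
\end{equation}
With these equations, the derivative $\mathsf v_tf_t(x_t)$ is a local martingale.

Split $B=B^0+B^1$ into independent parts, where $B^0_{ij}$ has variance $(1+\delta_{ij})/(8N)$. The law of $B^0$ is invariant under $B^0\mapsto UB^0U^\top$ for all $U\in{\rm U}(N)$. So the part of the generator due to $B^0$ commutes with every $D_\xi$. Therefore $\mathsf v_tf_t(x_t)$ is still a local martingale if we delete from \eqref{eq-lift} all terms that involve both $\xi$ and $B^0$.

The drift of $\mathsf v_tf_t(x_t)$ is an affine function of the It\^o coefficients of $(\xi,y,m)$. We may thus also average the two systems, that is, multiply those terms by $\frac12$. From now on $(\xi,y,m)$ solves the averaged system, starting from $(\xi_0,0,0)$. The tangency conditions $y=-r\bar y$ and $\im m=u^*y+y^*u$ are linear, so they are preserved as well.

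\medskip\noindent\emph{Step 2: estimates.}
Consider vectors $w$ solving the equation for $u$, with $B^0$ replaced by the average of $B^0$ and an independent copy, and with the corresponding It\^o drift. Then $\xi_t$ is the expectation, over the copy, of a sum of matrices $ww^*$. Hence $\xi_t\ge0$, and $\Tr\xi_t$ is a martingale. Also \eqref{eq-J} and \eqref{eq-QV} hold for $J_i=\xi_{ii}$, with $\Lambda_i$ replaced by a number at least $\kappa a_i/2$. So Lemma \ref{lem-mom} applies to $\rho_\xi=\Tr a\xi$.

Let $\tau$ be the first time at which $\|Z-i\|\ge\frac12$ or $\Tr\xi\ge2p$. Before $\tau$, all moments of $\rho(u)$ and $\rho_\xi$ are $\preceq1$. The brackets of $Z$ and $\Tr\xi$ grow at rates at most $C\rho(u)^2/N$ and $Ca_*\rho_\xi/N$. By the Burkholder inequality, $\PP(\tau\le3t_N)$ is smaller than every power of $N$.

Let $\|\cdot\|_2$ be the Hilbert--Schmidt norm. For the system \eqref{eq-lift}, the terms with $\Lambda$ cancel in the drift of $\|\xi\|_2^2$. What remains is
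\[
2\,\EE\Tr(\xi r\,d\bar B\,\xi\,dB\,\bar r)/dt\le\frac CN\,\rho_\xi\,\Tr(ar^*\xi r)\le C\Big(\frac{\av{a^2}}N\Big)^{1/2}\rho_\xi\,\|\xi\|_2 .
\]
The share of $B^0$ in $\Lambda$ is a scalar $\Lambda^0\ge\frac1{16}$. Its two cancelling terms are $-4\Lambda^0\|\xi\|_2^2$ from the drift of $\xi$, and $+4\Lambda^0\|\xi\|_2^2$ from the quadratic variation. In the averaged system the first is multiplied by $\frac12$ and the second by $\frac14$. This leaves $-\Lambda^0\|\xi\|_2^2$. By Young's inequality,
\begin{equation}\label{eq-xi}
\EE\|\xi_t\|_2^21_{t<\tau}\preceq e^{-t/32}+N^{-1}.
\end{equation}

The terms $d\Jj\,y-\Lambda y\,dt$ alone give $|y|^2$ no drift. We also have
\[
|\EE[d\bar B\,\xi\,dB]\,\bar u|\le CN^{-1}a_*^{1/2}\rho_\xi\,\rho(u)^{1/2}dt .
\]
The same bound controls the covariation of $d\Jj\,y$ with the other terms in $dy$. So the drift of $|y|^2$ is at most
\[
CN^{-1}\big(\rho(u)\rho_\xi\|\xi\|_2+a_*^{1/2}\rho_\xi\,\rho(u)^{1/2}|y|\big).
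\]
The bracket of $m$ grows at a rate at most $CN^{-1}\rho(u)(a_*|y|^2+\rho_\xi)$. With \eqref{eq-xi} we conclude that, for $t\le3t_N$,
\begin{equation}\label{eq-ym}
\EE|y_{t\wedge\tau}|^2\preceq N^{-1},\qquad\EE|m_{t\wedge\tau}|^2\preceq N^{-3/4}.
\end{equation}

\medskip\noindent\emph{Step 3: integration by parts.}
For $t\le\tau$ we claim that
\begin{equation}\label{eq-dec}
\mathsf v=D_{0,B',0}+\Tt_{b'},\qquad\|B'\|_2\le C(\|\xi\|_2+|y|),\quad|b'|\le C(\|\xi\|_2+|y|+|m|).
\end{equation}
To see this, write $r=-UU^\top$ with $U$ unitary. Then $\hat u=U^*u$ and $\hat y=U^*y$ are real. Write $U^*\xi U=\xi_1+i\xi_2$ with $\xi_1,\xi_2$ real. Since $\hat u^\top\hat u\ge\frac12$, there are a real symmetric $B_2$ and a real $p\times p$ matrix $c$ with
\[
B_2\hat u+\hat uc=\hat y-\xi_2\hat u ,
\]
both bounded by a multiple of the right side. Take $B'=-U(\xi_1+iB_2)U^\top$. Then $\mathsf v-D_{0,B',0}$ has $\delta r=0$ and $\delta u=uc$. It therefore generates an affine map, and \eqref{eq-dec} follows.

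Let $q_t$ be the rate of quadratic variation of the martingale $f_t(x_t)$, so that $\EE\int q_t\,dt\le1$. The contribution of $B^0$ to $q_t$ gives $|D_{0,B',0}f_t|^2\le CN\|B'\|_2^2\,q_t$.

By optional stopping, $D_{\xi_0}f_0(x_0)=\EE\,\mathsf v_{t\wedge\tau}f_{t\wedge\tau}$ for $t\in[t_N,2t_N]$. The event $\tau\le t$ contributes less than any power of $N$, by \eqref{eq-ym}, \eqref{eq-dec} and Lemma \ref{lem-reg}. Average over $t$ and apply the Cauchy--Schwarz inequality. With \eqref{eq-xi} and \eqref{eq-ym} we get
\[
|D_{\xi_0}f_0(x_0)|\preceq\frac1{t_N}\Big(N\int_{t_N}^{2t_N}\EE\big(\|\xi\|_2^2+|y|^2\big)1_{t<\tau}\,dt\Big)^{1/2}+N^{-3/8}\preceq N^{-1/8}.\qedhere
\]
\end{proof}

Put $L=3t_N+1$. We now allow different columns of $\eta$ to be switched on during different time intervals.

\begin{coro}\label{coro-sym}
Suppose the first $p$ columns of $\eta$ are active only before time $t_0$, and any further columns only after time $t_0+L\le T$. Condition on the state at time $t_0$, with $\im Z>0$ in the first $p$ columns. Normalize these columns by an affine map so that their $Z_{t_0}$ equals $i$. Then every limit law of $\Ss^0$ is invariant under rotations of the first $p$ coordinates. If there are no further columns, the normalized closed matrix converges in law to $\Cc$.
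\end{coro}

\begin{proof}
By Lemma \ref{lem-mom} and \eqref{eq-star}, the bracket of $Z$ on $[t_0,t_0+1]$ is $\preceq a_*/N$. At time $t_0+1$ we therefore have $Z=i+o(1)$ and $\rho(u)\le N^{2\eps}$ with probability tending to one. Normalize again.

Let $\varphi$ be a polynomial in the entries of a matrix and their conjugates, and let $\delta=N^{-20}$. Let $f$ be the conditional expectation of $\varphi(\Ss^\delta)$ given the state at time $t_0+L$. The fields $\Tt_b$ on the first $p$ columns, and those of $\mathfrak c$, commute with the later evolution. So Proposition \ref{prop-sym} applies to a constant multiple of $f$. With Lemma \ref{lem-Weg}, it shows that $\Tt_b\varphi$ has mean zero under any limit law, for every rotation field $\Tt_b$. Rotations act linearly, so this is invariance.

The group ${\rm U}(p)$ acts transitively on symmetric unitary $p\times p$ matrices, and the invariant law is the COE.
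\end{proof}

\subsection{End of the proof}

Divide $[0,T]$ into $I_1=[0,T-2L]$, $I_2=[T-2L,T-L]$ and $I_3=[T-L,T]$. Use $3p$ columns, and feed $\eta$ into the $j$-th group during $I_j$. By linearity $X=\sum_{j,k\le3}X_{jk}$, where the $X_{jk}$ are the blocks of the enlarged closed matrix.

\emph{Main term.} The sum over $j,k\le2$ is the closed matrix when $\eta$ is switched off during $I_3$. Since $L/T\to0$, we have $Z_{T-L}\Rightarrow\Zz_1$. By Corollary \ref{coro-sym} this sum converges in law to $\Xx_s^{(p)}$.

\emph{Blocks with $j,k\ge2$.} We reverse time. The closed matrix is characterized by the condition that $\Phi_T$ maps the Lagrangian $r_0\oplus{\rm graph}(0)$ to one that meets $(-\zeta)\oplus{\rm graph}(X)$ in dimension equal to the number of columns. Translations of $Z$ commute with $\Phi_T$. So $-X$ is the closed matrix for $\Phi_T^{-1}$, started from $-\zeta$. This inverse is the same diffusion, driven by the reversed and negated noise.

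In reversed time, groups $2$ and $3$ are fed only during $[0,2L]$. For real $c$ and $x>0$, the holomorphic martingale property gives
\[
\EE\,e^{ix\,c^\top Z_{T-L}c}=e^{-x|c|^2L/T}\to1 .
\]
Hence $Z_{T-L}\to0$ in probability. Corollary \ref{coro-sym}, applied to each single column $uc$, shows that these blocks tend to zero in probability.

\emph{The block $X_{13}$.} Keep only groups $1$ and $3$, and apply Corollary \ref{coro-sym} with $t_0=T-2L$. The normalization is tight, because $Z_{t_0}\Rightarrow\Zz_1$. Let $\Ss$ be a limit in law of $\Ss^0$, with blocks indexed by $1$ and $3$. By invariance, $1+\Ss_{11}$ is almost surely invertible. The convergence $X_{33}\to0$ then means that $\Ss_{33}-\Ss_{31}(1+\Ss_{11})^{-1}\Ss_{13}=1$. Invariance under scalar rotations gives
\[
\Ss_{33}-e^{ix}\Ss_{31}(1+e^{ix}\Ss_{11})^{-1}\Ss_{13}=1\qquad\text{for almost every }x .
\]
The left side is a bounded holomorphic function of $e^{ix}$ in the unit disc. Averaging over $x$ yields $\Ss_{33}=1$, and so $\Ss_{13}=0$. Hence $X_{13}\to0$ in probability. This proves Theorem \ref{theo-SDE}.\qed

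\section{Application to random Schr\"odinger operators}\label{sec-RSO}

\subsection{Elliptic and hyperbolic channels}

Let $\Ee_d$ consist of the $E\in I$ that satisfy the following two conditions.
\begin{enumerate}
\item[(a)] $\big||E-e_j|-2\big|\ge d^{-1-\eps}$ for all $j$.
\item[(b)] $|\exp(i\sum_jn_jk_j)-1|\ge d^{-C_0}$ for every integer vector $(n_j)$, indexed by the elliptic channels, with $0<\sum|n_j|\le4$.
\end{enumerate}
Condition (b) is a quantitative form of the chaoticity condition of \cite{VV,SV}.

\begin{lemma}
For a suitable absolute constant $C_0$, we have $|I\setminus\Ee_d|=O(d^{-\eps})$.
\end{lemma}

\begin{proof}
Condition (a) removes a set of measure $O(d^{-\eps})$. For (b), fix $(n_j)$ and let $z_j+z_j^{-1}=E-e_j$. The product
\[
Q=\prod_{\pm}\Big(\prod_{j:\,n_j\ne0}z_j^{\pm n_j}-1\Big)
\]
over all choices of signs is a polynomial of bounded degree in $E$ and at most four of the $e_j$.

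If these $e_j$ are distinct points of $[-2,2]$, then $Q$ does not vanish identically in $E$. Otherwise some sum $\sum\pm n_j((E-e_j)^2-4)^{-1/2}$ would vanish for all $E>2+\max e_j$, whereas exactly one term blows up at the endpoint. The $e_j$ are separated by $cd^{-2}$. So by \L ojasiewicz's inequality, some coefficient of $Q$ as a polynomial in $E$ is at least $d^{-C}$ in modulus.

By the Remez inequality, $|Q|\le2^{15}d^{-C_0}$ holds only on a set of measure $O(d^{-5})$ if $C_0$ is large. When the channels involved are elliptic, each factor of $Q$ has modulus at most $2$. Finally, there are $O(d^4)$ vectors $(n_j)$.
\end{proof}

Let $E\in\Ee_d$. The number $N$ of elliptic channels is of order $d$. Near $E\pm2$ the spacing of the $e_j$ is of order $1/d$, since $I$ avoids $0$ and $\pm4$. By (a), the numbers $a_j=1/v_j$ therefore satisfy the Assumptions.

In the eigenbasis of $\mathbb Z_d$, the entries of $V_k$ satisfy
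\begin{equation}\label{eq-cov}
\EE V_{ij}^2=\EE V_{ii}V_{jj}=\frac{1+\omega_{ij}}{d+1},\qquad\omega_{ij}=\tfrac12\delta_{ij}+\tfrac12\delta_{i+j,d+1}.
\end{equation}
This $\omega$ satisfies the Assumptions as well. We let one slice correspond to time $\lambda^2N/(d+1)$, and put $T=n\lambda^2N/(d+1)$. Then $T\ge N^{1/3}$ for large $d$, and the quantity that converges to $s$ in Theorem \ref{theo-SDE} is exactly $n/\ell$.

Let $P=\diag(z_j)$, where $z_j=e^{-ik_j}$ on elliptic channels and $|z_j|<1$ on hyperbolic ones. The outgoing free Green function between slices $k$ and $k'$ is $P^{|k-k'|}G_0$, with $G_0=(P-P^{-1})^{-1}$. On elliptic channels $G_0=i/v_j$. On hyperbolic channels it is real, with $c\le|G_0|\le d$, and $|z_j|\le1-1/d$ there.

\subsection{Proof of Theorem \ref{theo-A}}

Let $g$ be an $nd\times p$ matrix of independent centered Gaussians with variance $1/\nu$. Let $c_d$ be the trace of the hyperbolic part of $G_0$, divided by $\sum a_j$. The matrix
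\[
X_d=g^\top(H-E)^{-1}g-c_d
\]
has the form \eqref{eq-OV}, and the numbers $1/\alpha_j$ are the eigenvalues of $\nu(H-E)$. By Proposition \ref{prop-pp}, it suffices to show that $H-E$ is invertible with probability tending to one and that $X_d\Rightarrow\Xx_s^{(p)}$. We do this by comparison with the diffusion. The argument is a quantitative counterpart of the fixed-width limit in \cite{SV}.

Write $O^*(x)$ for $O(d^Cx)$ with an absolute exponent $C$. Replace by zero all entries of the $V_k$ and of $g/\lambda$ that exceed $\lambda^{-3/4}$ in modulus. This alters the model with probability $O^*(\lambda^{1/4})$. It changes the first two moments of $\lambda V_k$ and $g_k$ by $O^*(\lambda^{5/2})$.

\medskip\noindent\emph{Step 1: the recursion.}
Let $G$ be the outgoing Green function at energy $E$ of the half-strip, with the potential and $g$ kept only on the slices before $k$. Put
\[
\Gamma=G(k,k),\qquad\Psi=G(k,\cdot)g,\qquad Z=g^\top Gg-(k-1)c_d/n .
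\]
With $W=\lambda V_k$, the resolvent identity shows that we pass from $k$ to $k+1$ by applying, in this order,
\begin{align*}
&\Psi\mapsto\Psi+\Gamma g_k,&&Z\mapsto Z+g_k^\top\Psi+\Psi^\top g_k+g_k^\top\Gamma g_k-c_d/n,\\
&(\Gamma,\Psi)\mapsto(1+\Gamma W)^{-1}(\Gamma,\Psi),&&Z\mapsto Z-\Psi^\top W(1+\Gamma W)^{-1}\Psi,\\
&\Gamma-G_0\mapsto P(\Gamma-G_0)P,&&\Psi\mapsto P\Psi .
\end{align*}
Define $r$ and $u$ through the elliptic blocks,
\[
\Gamma_{\rm ee}=i\,a^{1/2}(1+P^krP^k)\,a^{1/2},\qquad\Psi_{\rm e}=\sqrt2\,a^{1/2}P^ku .
\]
The self-energy of the lead has imaginary part $v_j/2$ on elliptic channels and zero on hyperbolic ones. So the Ward identity says precisely that $x_k=(r,u,Z)$ is a state as in Section 1.1. Initially it equals $(-1,0,0)$.

Stop when $\|Z\|\ge d$. The elliptic blocks are then $O^*(1)$. By induction on $k$, the recursion is well defined, and the hyperbolic rows of $\Gamma-G_0$ and $\Psi$ are
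\begin{equation}\label{eq-hyp}
O^*\big(\lambda^{1/4}+(1-1/d)^k\big).
\end{equation}

\medskip\noindent\emph{Step 2: averaging.}
Without hyperbolic channels, the first two lines of the recursion are exactly the time-one flows of $D_{0,0,\eta}$ and $D_{A,B,0}$, where
\[
\eta=P^{-k}a^{1/2}g_k/\sqrt2,\qquad A=-P^{-k}a^{1/2}Wa^{1/2}P^k,\qquad B=-P^{-k}a^{1/2}Wa^{1/2}P^{-k}.
\]
Now include the hyperbolic channels and expand to second order. The first order terms have conditional mean zero. In the second order terms we use \eqref{eq-hyp}. The hyperbolic channels then have two effects. They add the effective potential $-\EE[W_{\rm eh}G_0W_{\rm he}]$, and they produce a real drift of $Z$ that is cancelled by $c_d/n$.

Let $F(t,x)$ have polynomially bounded derivatives in $t$ and along $\mathfrak h$, up to order four in $x$. The fields in $\mathfrak h$ span the tangent space, with coefficients $O^*(1)$ while $\|Z\|\le2d$. By Taylor's formula, the conditional mean of the increment of $F$ in step $k$ is
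\[
\frac Tn(\partial_t+\mathcal L_k)F+O^*\big(\lambda^{9/4}+\lambda^2(1-1/d)^k\big).
\]
Here $\mathcal L_k$ is a second order operator. It is a trigonometric polynomial in $k$, whose frequencies are of the form $\sum n_jk_j$ with $\sum|n_j|\le4$.

Its formally constant terms come from $A_{ij}A_{ji}$, $A_{ii}A_{jj}$, $B_{ij}\bar B_{ij}$, $\eta_{jb}\bar\eta_{jb}$, and the diagonal of the effective potential. By \eqref{eq-cov} they add up to $\mathcal L+D_\theta$, where $\mathcal L$ generates the diffusion and $\theta$ is real diagonal.

By (b), all other frequencies have partial sums $O^*(1)$. The state moves by $O^*(\lambda^{1/4})$ per step, and $n=O^*(\lambda^{-2})$. Summation by parts therefore shows that these frequencies contribute $O^*(\lambda^{1/4})$ in total. Consequently, if $(\partial_t+\mathcal L+D_\theta)F=0$, then the expectation of $F$ at the stopped final state differs from its initial value by $O^*(\lambda^{1/4})$. This tends to zero when $\lambda\le d^{-C}$ and $C$ is large.

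\medskip\noindent\emph{Step 3: the boundary condition.}
First take $F=\re\Tr\tilde Z(\tilde Z+id)^{-1}$ with $\tilde Z=Z+i(1-t/T)$. This solves the backward equation and is nonnegative. It is $O(1/d)$ initially, and at least $c$ when $\|Z\|\ge d$. So the probability of stopping tends to zero.

Next take $F(t,\cdot)=e^{(T-t)D_\theta}P_{T-t}f$, which is admissible by Lemma \ref{lem-reg}. We find that $\EE f(x_{n+1})$ agrees up to $o(1)$ with its value for the diffusion, followed by a fixed diagonal rotation. This rotation only changes $\zeta$ in \eqref{eq-closed}.

Put $\zeta=P^{-2(n+1)}$ on the elliptic channels and $\delta=N^{-20}$. Choose for $f$ a smooth cutoff of $N^{-9}\|(r+(1+\delta)\zeta)^{-1}\|_2^2$. Lemma \ref{lem-Weg} then gives $\|(r+\zeta)^{-1}\|\le CN^{9/2}$ for the discrete model, with probability tending to one.

On this event \eqref{eq-hyp} shows that $\Gamma$ is invertible at $k=n+1$. Hence $H-E$ is invertible, and imposing $\psi_{n+1}=0$ gives
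\[
X_d=Z-\Psi^\top\Gamma^{-1}\Psi=Z+2i\,u^\top(r+\zeta)^{-1}u+o(1)=X^\delta+o(1).
\]
Finally choose $f=\varphi(\Ss^\delta)$ with $\varphi$ a polynomial. Theorem \ref{theo-SDE} gives $X_d\Rightarrow\Xx_s^{(p)}$, which completes the proof.\qed

\appendix
\section{The limit processes}

We prove Theorem \ref{theo-Xi}. By Proposition \ref{prop-pp}, $\Xx_s^{(p)}$ has the form \eqref{eq-OV}, with $\Xi(\varpi)=\Xi_s$. Write $\mathsf s_k(X)$ for the $k$-th largest singular value of $X$.

For $s=0$ we have $\Xx_0^{(p)}=\Cc$. So (i) is the classical local limit of the COE \cite{Me}. Continuity in $s$ follows from continuity of the law of \eqref{eq-Xs} and Proposition \ref{prop-pp}.

\subsection{The Poisson limit}

Let $\tilde\Zz$ solve \eqref{eq-lim} on $[0,\infty)$ with $s=1$, and let $\tilde\Yy=\im\tilde\Zz$. For a general parameter $s$, $\Zz_1$ has the law of $\tilde\Zz_s/s$. Each diagonal entry of $\tilde\Yy_t$ has the law of $\int_0^te^{\sqrt2W_x-x}dx$, with $W$ a standard Brownian motion. So $\tilde\Yy_t$ is tight, and $\Xx_s^{(p)}-\Zz_1\to0$ in probability as $s\to\infty$.

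Bounded holomorphic functions of $\hat\Zz_t=\Zz_t+i(1-t)$ are martingales. Hence $\EE\,e^{i\Tr\Theta\Zz_1}=e^{-\Tr\Theta}$ for $\Theta\ge0$, and $\Zz_1$ is tight. Let $X$ be any limit in law as $s\to\infty$. Then $\Tr X$ is Cauchy with scale $p$. The law of $X$ is invariant under $X\mapsto-X$ and under orthogonal conjugation.

We need a bound of Minami type \cite{Mi}. For $y>0$, the matrix $Z'=i+y(\hat\Zz+iy)^{-1}$ is a bounded martingale with $\im Z'\ge0$. Its brackets are
\[
d[Z'_{ab},Z'_{cd}]=0,\qquad d[Z'_{ab},\bar Z'_{cd}]=(\Pi_{ac}\Pi_{bd}+\Pi_{ad}\Pi_{bc})\,dt
\]
with a Hermitian matrix $\Pi\ge0$. The principal $2\times2$ minor of $\im Z'$ with indices $a,b$ therefore has drift $\frac12(2\re\Pi_{ab}^2-|\Pi_{ab}|^2-\Pi_{aa}\Pi_{bb})\le0$. Initially $\im Z'=1/(1+y)$, and in the limit its final value is $X^2/(X^2+y^2)$. Hence
\begin{equation}\label{eq-Minami}
\PP(\mathsf s_2(X)\ge y)\le2p^2y^{-2}.
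\end{equation}

Write $X=(\Tr X)\,ee^\top+O(\mathsf s_2(X))$, where $e$ is the eigenvector of the eigenvalue of largest modulus. It may be taken uniform on the sphere and independent of the spectrum. We have
\[
|\cos(x+x')-\cos x|\le C\min(1,|x'|)\min(1,|x|+|x'|).
\]
Together with \eqref{eq-Minami} and the Cauchy--Schwarz inequality, this gives, for real symmetric $\Theta$,
\begin{equation}\label{eq-psi}
\EE\,e^{i\Tr\Theta X/m}=1-\psi(\Theta)/m+o(1/m),\qquad\psi(\Theta)=\EE|g_1^\top\Theta g_1| .
\end{equation}
The error is uniform over all limits $X$ as $m\to\infty$.

Next we show that the initial value of $\tilde\Yy$ is immaterial. Consider the equation of size $2p$ with initial value $\diag(iY_0,0)$ and drift $\diag(0,i)$. A solution is obtained as a limit of solutions with positive definite initial values. The sum of its four blocks solves the equation of size $p$ started at $iY_0$, and its second diagonal block solves it started at $0$. The real part of their difference is a martingale with bracket at most
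\[
C\int_0^\infty\Tr\tilde\Yy_{11}\,(\Tr\tilde\Yy_{11}+\Tr\tilde\Yy_{22})\,dt .
\]
The diagonal entries of $\tilde\Yy_{11}$ are constant multiples of $e^{\sqrt2W_t-t}$, and $\Tr\tilde\Yy_{22}$ is a submartingale with mean $pt$. So this integral is tight, uniformly for bounded $Y_0$. After division by $s$ the difference vanishes.

Apply the Markov property at the times $js/m$. It follows that, for every $m$, each limit $X$ is the average of $m$ independent copies of another limit. By \eqref{eq-psi}, $\EE\,e^{i\Tr\Theta X}=e^{-\psi(\Theta)}$. This is the characteristic function of the principal value sum $\sum_jg_jg_j^\top/x_j$ over a Poisson process $\{x_j\}$ of intensity $1/\pi$. Proposition \ref{prop-pp} now gives (ii).

\subsection{Level repulsion and distinctness}

All moments of $\Zz_1$ are finite, and $\mathsf s_k(\Xx_s^{(p)})\le\|\re\Zz_1\|+\|\Yy_1\|\,\mathsf s_k(\Cc)$. The COE eigenvalue density therefore gives
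\begin{equation}\label{eq-tail}
\PP\big(\mathsf s_k(\Xx_s^{(p)})>y\big)=O(y^{-k(k+1)/2}).
\end{equation}
Suppose $|\alpha_1|,|\alpha_2|\ge1/\delta$ in \eqref{eq-OV}. Take $p=4$ and resample $g_1,g_2$ to obtain $X'$ from $X$. With probability at least $\frac12$, we have $c/\delta\le\mathsf s_3(X-X')\le\mathsf s_2(X)+\mathsf s_2(X')$. With \eqref{eq-tail} this proves the bound $O(\delta^3)$ in (iii).

Now let $p=2$. Given $\Zz_1$, the inverse of $\Xx_s^{(2)}$ has density
\[
x\mapsto c\,(\det\Yy_1)^{3/2}\,|\det(1-x\Zz_1)|^{-3}.
\]
By dominated convergence,
\begin{equation}\label{eq-Cs}
\lim_{y\to\infty}y^3\,\PP\big(\mathsf s_2(\Xx_s^{(2)})>y\big)=c'\,\phi(s),\qquad\phi(s):=\EE(\det\Yy_1)^{3/2}.
\end{equation}

We claim that the law of $\Xi_s$ determines $\phi(s)$. If $\Xi_s$ and $\Xi_{s'}$ have the same law, we can realize the two matrices \eqref{eq-OV} with the same $\alpha$ and $g_j$. Their difference is then a scalar plus a GOE matrix, of total size $\mu=|\beta-\beta'|+\sqrt{\gamma+\gamma'}$. For $p=5$ and given $\mu$, we have $c\mu\le\mathsf s_5(X-X')\le\mathsf s_3(X)+\mathsf s_3(X')$ with probability at least $\frac12$. By \eqref{eq-tail}, $\PP(\mu>y)=O(y^{-6})$. Such a difference does not affect the limit \eqref{eq-Cs}, which proves the claim.

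It remains to show that $\phi$ is strictly increasing. Write the generator of $\Yy$ as $s\mathcal L_0+\partial$, where $\partial$ is the derivative in the direction of the identity. For $Y,M>0$, direct differentiation gives
\begin{equation}\label{eq-sub}
\mathcal L_0\det(Y+M)^{3/2}=\tfrac34(q_1-q_2)^2\det(Y+M)^{3/2},
\end{equation}
where $q_1,q_2$ are the eigenvalues of $(Y+M)^{-1}Y$.

Let $d\mathcal A=\sqrt{s/2}\,dW\,\mathcal A-(s/2)\mathcal A\,dt$ with $\mathcal A_0=1$, where $W$ has independent standard Brownian entries. Consider the process $\mathcal A_t\big(Y+\int_0^t\mathcal A_x^{-1}\mathcal A_x^{-\top}dx\big)\mathcal A_t^\top$. Its eigenvalues $y_1,y_2$ have the same generator as those of $\Yy$, namely
\[
\sum_j\Big(s\,y_j^2\,\partial_j^2+\Big(1+\frac{s\,y_1y_2}{y_j-y_{3-j}}\Big)\partial_j\Big).
\]
Hence $F(t,Y)=\EE[(\det\Yy_1)^{3/2}\mid\Yy_t=Y]$ is a positive mixture of the functions $\det(Y+M)^{3/2}$ with $M>0$. For $s'>s$, apply It\^o's formula to $F$ along the process $\Yy'$ with parameter $s'$. This gives
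\[
\phi(s')-\phi(s)=(s'-s)\int_0^1\EE\,\mathcal L_0F(t,\Yy'_t)\,dt .
\]
The right side is positive by \eqref{eq-sub}, since $\Yy'_t$ has a density. This completes the proof of Theorem \ref{theo-Xi}.\qed

\end{document}
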